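\documentclass[reqno,a4paper,11pt]{amsart}
\usepackage[top=1in,bottom=1in,left=1.2in,right=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\wC}{\widehat{\mathbb C}}
\newcommand{\RZ}{\mathbb R/\mathbb Z}
\newcommand{\CC}{\mathcal C}
\newcommand{\HH}{\mathcal H}
\newcommand{\JJ}{\mathcal J}
\newcommand{\KK}{\mathcal K}
\newcommand{\LL}{\mathcal L}
\newcommand{\OO}{\mathcal O}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\inter}{int}

\title[Boundedness of capture components]{Limits and boundedness of capture components for rational maps}
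\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study capture components in the moduli space of rational maps of any degree. We determine the boundary parameters to which the natural parametrization of such a component extends continuously, and we describe the limit maps. As an application, we solve Milnor's boundedness problem for these components. A capture component is unbounded if and only if some invariant lamination in the strictly preperiodic Fatou components of its center has a cycle, and this condition is decidable. Every bounded capture component has a locally connected boundary consisting of semi-hyperbolic maps.

\vspace{0.1cm}
\noindent{\bf AMS(2020) Subject Classification}: 37F10, 37F20, 37F31, 37F46.
\end{abstract}
\maketitle

\section{Introduction}

For $d\ge2$, let $\mathrm{rat}_d$ be the space of M\"obius conjugacy classes of rational maps of degree $d$. A subset of $\mathrm{rat}_d$ is \emph{bounded} if its closure is compact. Milnor \cite{Milnor93} asked how one can decide whether a given hyperbolic component is bounded. A hyperbolic map with connected Julia set has parameters of two kinds. Some describe the return maps of the periodic Fatou components, and the others describe the critical orbits that start in strictly preperiodic components. In this paper we answer Milnor's question for the parameters of the second kind, with no restriction on the degree or on the way Fatou components touch.

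We first describe the setting. Let $f_0$ be a hyperbolic postcritically finite rational map of degree $d$, with Julia set $J$, and let $\HH\subset\mathrm{rat}_d$ be its hyperbolic component. The \emph{capture component} with center $f_0$ is
\[
\CC(f_0):=\{[f]\in\HH:\ \text{every critical point in a periodic Fatou component is periodic}\}.
\]
A Fatou component is \emph{captured} if it is not periodic. There is a natural parametrization $\Phi:\inter\LL\to\CC(f_0)$, where $\LL$ is a closed topological ball. A point $P\in\LL$ assigns to each Fatou component $Z$ of $f_0$ a filled lemniscate $K_Z\subset\C$, whose boundary is parametrized by the angles of the internal rays of $Z$, see Section \ref{sec:model}. If $P\in\partial\LL$, some of the lemniscates are pinched. This identifies finitely many angles in each captured component, and we call such a system of identifications a \emph{capture lamination}. Capture laminations have a purely combinatorial description, see Definition \ref{def:lam}.

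To a capture lamination we attach a graph $G$. Its vertices are the points of $J$ and the classes of angles, and each internal ray is an edge joining its class to its landing point. We say that the lamination, or the parameter $P$, is \emph{obstructed} if $G$ has a cycle. Thus an obstruction is a closed chain of pinched chords running through touching Fatou components.

Recall that a rational map is \emph{semi-hyperbolic} if it has no parabolic cycle and no recurrent critical point in its Julia set \cite{CJY}. Our main result says that only a cycle can prevent convergence.

\begin{theorem}\label{main}
Let $P\in\LL$ be unobstructed. Then for every sequence $P_n\in\inter\LL$ tending to $P$, the classes $\Phi(P_n)$ converge in $\mathrm{rat}_d$, and the limit $[g]$ depends only on $P$. The map $g$ is semi-hyperbolic. On its Julia set, it is conjugate to the quotient of $f_0|_J$ obtained by identifying the points that lie in the same component of $G$.
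\end{theorem}

Compactness is part of the conclusion, and it is the main difficulty. The postcritical set of $g$ may be infinite, the closures of Fatou components may meet in Cantor sets, and no puzzle is assumed. The hypothesis is sharp: $\Phi$ is unbounded in every neighborhood of an obstructed parameter (Proposition \ref{prop:diverge}).

As an application, we characterize the bounded capture components. A capture lamination, or a parameter $P$, is \emph{rational} if all its nontrivial classes consist of rational angles.

\begin{theorem}\label{thm:bdd}
For every hyperbolic postcritically finite rational map $f_0$, the following are equivalent.
\begin{enumerate}
\item The capture component $\CC(f_0)$ is unbounded.
\item Some capture lamination of $f_0$ is obstructed.
\item Some rational capture lamination of $f_0$ is obstructed.
\end{enumerate}
There is an algorithm which, given $f_0$ with algebraic coefficients, decides whether these conditions hold. If they fail, then $\Phi$ extends continuously to $\LL$, and the boundary $\ov{\CC(f_0)}\setminus\CC(f_0)=\Phi(\partial\LL)$ is locally connected and consists of semi-hyperbolic maps.
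\end{theorem}

Both alternatives occur, see Example \ref{ex}. The same criterion applies in every hyperbolic component with connected Julia sets when the return maps of the periodic components range over a compact set (Corollary \ref{cor:fiber}). For Newton maps, a fixed point argument excludes cycles.

\begin{corollary}\label{cor:newton}
In every degree, each capture component whose center is a Newton map is bounded. Its boundary is locally connected and consists of semi-hyperbolic Newton maps.
\end{corollary}

Most earlier boundedness theorems concern components of disjoint type, in which no critical point is captured. They are due to Epstein \cite{Epstein} for quadratic maps, to Nie and Pilgrim \cite{NP1,NP2} for quartic Newton maps and bicritical maps, and to Dudko and Luo \cite{DL} for Sierpi\'nski carpets in all degrees. Gao and Nie \cite{GN} classified the bounded components of quartic Newton maps by perturbing graphs of internal rays, and raised the problem in higher degrees. The boundedness in Corollary \ref{cor:newton} extends their type FE2 case. Makienko \cite{Makienko} and Tan \cite{Tan} produced unbounded components by pinching in periodic Fatou components. For disjoint type, Dudko and Luo conjecture that the divergent boundary parameters form the closure of the rational divergent ones, and announce a proof. Our results give the corresponding statement for capture components.

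Boundaries of capture components have been described in several one-parameter families, see e.g.\ \cite{QRWY,RWY,Timorin}. The closest work in higher dimension is that of Cao, Wang and Yin \cite{CWY} on polynomials, where boundedness is automatic. Using external rays, they prove that the boundary maps are semi-hyperbolic and that the boundary is a sphere. Our space $\LL$ is an unmarked version of their model space, which goes back to Milnor \cite{Milnor12}.

The proof of Theorem \ref{main} runs as follows. We collapse the lamination to obtain a map $F$ of a topological sphere $S$. Counting the internal rays that land at a point shows that the critical points of $F$ in its Julia set are not recurrent. We project the dynamical plane of $\Phi(P_n)$ to $S$, and let $M_n$ be, up to an additive constant, the modulus of the family of paths whose projection has a definite diameter. We split this family into three parts. The paths that enter the Fatou set have bounded modulus. The paths that pass very near a pinched point have modulus at most $\epsilon M_n$, by non-recurrence. The remaining paths follow continua in $J$, and they have modulus at most $\epsilon M_n$ because $J$ has zero area. Hence $M_n$ is bounded, which gives compactness. The principle of comparing a degeneration with its own pullbacks is Kahn's \cite{Kahn}, and the third estimate is modeled on the use of combinatorial modulus in \cite{HP}.

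We do not treat degenerations of the return maps on periodic components. So Theorem \ref{thm:bdd} does not decide whether the whole of $\HH$ is bounded when $\CC(f_0)$ is. We also do not claim that the extension of $\Phi$ is injective.

Section \ref{pre} introduces the model space and the laminations. Section \ref{sec:main} proves Theorem \ref{main}. Section \ref{sec:bdd} treats obstructed parameters and proves Theorem \ref{thm:bdd} and its consequences.

\section{Preliminaries}\label{pre}

In Section \ref{sec:rays} we count the internal rays of $f_0$ that land at a point. Section \ref{sec:model} defines $\LL$ and $\Phi$, and Section \ref{sec:lam} studies capture laminations. We refer to \cite{Milnor06} for the standard facts on rational maps. We also need the following rigidity theorem, which is known more generally for topological Collet--Eckmann maps.

\begin{theorem}[Przytycki--Rohde \cite{PR}, see also \cite{Haissinsky}]\label{thm:rigid}
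Let $g$ and $\tilde g$ be semi-hyperbolic rational maps with nonempty Fatou sets. A homeomorphism of $\wC$ that conjugates $g$ to $\tilde g$ and is conformal on the Fatou set is a M\"obius transformation.
\end{theorem}

\subsection{Internal rays of the center}\label{sec:rays}

The set $J$ is connected and locally connected, and has zero area. For each $\epsilon>0$, only finitely many Fatou components have diameter greater than $\epsilon$. For a Fatou component $Z$, write $Z':=f_0(Z)$ and $\delta_Z:=\deg(f_0|_Z)$. Fix Riemann maps $\phi_Z:\D\to Z$, extended continuously to $\ov\D$, such that
\[
f_0(\phi_Z(z))=\phi_{Z'}(z^{\delta_Z}).
\]
A \emph{ray} is a pair $(Z,\theta)$ with $\theta\in\RZ$. It represents the arc $\phi_Z([0,1]e^{2\pi i\theta})$, and \emph{lands} at $x_Z(\theta):=\phi_Z(e^{2\pi i\theta})$. Put $\sigma(Z,\theta):=(Z',\delta_Z\theta)$. Since $f_0$ is a local homeomorphism near $J$, the map $\sigma$ is a bijection from the rays landing at $x$ to the rays landing at $f_0(x)$. Let $v(x)$ be the number of these rays.

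\begin{lemma}\label{lem:valence}
The function $v$ is bounded. If $y$ is a limit point of the sequence $(f_0^k(x))_{k\ge0}$, then at least $v(x)$ rays of periodic components land at $y$.
\end{lemma}

\begin{proof}
The rays of periodic components form finitely many circles. We place distinct circles at distance $1$. Consider pairs of distinct such rays with a common landing point. The pairs at distance at least $1/(2d)$ form a compact set. So their images under $\sigma$ are at distance at least some $\epsilon\in(0,1/(2d))$. For a pair at distance less than $1/(2d)$, the map $\sigma$ multiplies the distance by $\delta_Z$, which is at least $2$ once in each period. Hence along the orbit of any pair, the distance is eventually always at least $\epsilon$.

It follows that any finite set of rays landing at $x$ is sent by $\sigma^k$, for all large $k$, to an $\epsilon$-separated set of rays of periodic components. This bounds $v(x)$. Passing to a limit gives the second claim.
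\end{proof}

In particular, no ray of a captured component lands at a periodic point. Moreover, a ray lands at a (pre)periodic point if and only if its angle is rational.

\subsection{The model space}\label{sec:model}

We assume that some captured component contains a critical point, since otherwise $\CC(f_0)$ is a point. Consider the families $P=(P_Z)$ in which $P_Z$ is a monic centered polynomial of degree $\delta_Z$, with $P_Z(z)=z^{\delta_Z}$ if $Z$ is periodic or $\delta_Z=1$. They form a finite dimensional complex affine space. Put $Q_Z:=\mathrm{id}$ for periodic $Z$ and $Q_Z:=Q_{Z'}\circ P_Z$ for captured $Z$, and let $D_Z:=\deg Q_Z$. Only finitely many distinct compositions $Q_Z$ occur. Let $\|P\|$ be the largest modulus of their finite critical values, and set
\[
\LL:=\{P:\|P\|\le1\}.
\]
For $t>0$, define $P^t$ by
\begin{equation}\label{eq:stretch}
Q^t_Z(z)=t\,Q_Z(t^{-1/D_Z}z).
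\end{equation}
This multiplies each free coefficient by a positive power of $t$, and $\|P^t\|=t\|P\|$. Also $\|P\|=0$ only if every $P_Z$ is a monomial. Thus $\LL$ is a closed topological ball with interior $\{\|P\|<1\}$.

For $P\in\LL$, the set $K_Z:=Q_Z^{-1}(\ov\D)$ is a union of finitely many closed Jordan disks, attached to one another in the pattern of a tree. It is a single disk if $P\in\inter\LL$. Let $B_Z:\C\setminus\ov\D\to\C\setminus K_Z$ be the Riemann map tangent to the identity at $\infty$. Then $Q_Z(B_Z(z))=z^{D_Z}$. Hence the boundary values $b_Z(\theta):=B_Z(e^{2\pi i\theta})$ are jointly continuous in $(P,\theta)$, and $P_Z(b_Z(\theta))=b_{Z'}(\delta_Z\theta)$.

A hyperbolic map $f$ \emph{realizes} $P\in\inter\LL$ if there are an orientation preserving homeomorphism $h$ of $\wC$, conjugating $f_0|_J$ to $f|_{J(f)}$, and continuous maps $\psi_Z:K_Z\to\ov{h(Z)}$, conformal from $\inter K_Z$ onto $h(Z)$, such that
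\[
f\circ\psi_Z=\psi_{Z'}\circ P_Z\qquad\text{and}\qquad\psi_Z\circ b_Z=h\circ x_Z.
\]
The next statement is a form of the standard parametrization of hyperbolic components \cite{McMullen,Milnor12}.

\begin{proposition}\label{prop:param}
Each $P\in\inter\LL$ is realized by a unique class $\Phi(P)\in\mathrm{rat}_d$. The map $\Phi$ is continuous, and its image is $\CC(f_0)$.
\end{proposition}

\begin{proof}
Choose quasiconformal homeomorphisms $\kappa_Z:\ov\D\to K_Z$ that agree with the analytic continuation of $B_Z$ near the unit circle. We let $\kappa_Z$ depend only on $Q_Z$, and take it to be the identity when $Q_Z$ is. On each $Z$, replace $f_0$ by $\phi_{Z'}\kappa_{Z'}^{-1}P_Z\kappa_Z\phi_Z^{-1}$. This changes $f_0$ only on compact subsets of finitely many captured components, and an orbit visits each of them at most once. The measurable Riemann mapping theorem gives a realization, which can locally be chosen continuously in $P$. Two realizations are conjugate by a homeomorphism that is conformal on the Fatou set, so uniqueness follows from Theorem \ref{thm:rigid}. Since $\inter\LL$ is connected, the image of $\Phi$ lies in $\CC(f_0)$.

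Conversely, let $[f]\in\CC(f_0)$. By $J$-stability, some orientation preserving homeomorphism $h$ of $\wC$ conjugates $f_0$ to $f$ near $J$. It labels the prime ends of each $h(Z)$ by angles. For periodic $Z$, take $\psi_Z$ to be the inverse B\"ottcher coordinate that respects the labels. Let $Z$ be captured, and suppose that $\psi_{Z'}$ is defined. Attach $\wC\setminus\D$ to the prime end compactification of $h(Z)$ according to the labels. Extend $\psi_{Z'}^{-1}\circ f$ to the resulting sphere by $z\mapsto B_{Z'}(z^{\delta_Z})$. Pulling back the complex structure and uniformizing gives $P_Z$ and $\psi_Z$.
\end{proof}

\subsection{Capture laminations}\label{sec:lam}

The \emph{hull} of a finite set $\Theta\subset\RZ$ is the Euclidean convex hull of the points $e^{2\pi i\theta}$, $\theta\in\Theta$.

\begin{definition}\label{def:lam}
A \emph{capture lamination} of $f_0$ is a family of equivalence relations $\sim_Z$ on $\RZ$, one for each Fatou component, with the following properties.
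\begin{enumerate}
\item The relation $\sim_Z$ is trivial if $Z$ is periodic.
\item Each $\sim_Z$ has finitely many nontrivial classes. They are finite and have pairwise disjoint hulls.
\item Multiplication by $\delta_Z$ maps each class of $\sim_Z$ onto a class of $\sim_{Z'}$. It commutes with taking the next element of a class in the positive cyclic order.
\end{enumerate}
\end{definition}

Each $P\in\LL$ defines a capture lamination, in which $\theta\sim_Z\theta'$ means $b_Z(\theta)=b_Z(\theta')$.

\begin{lemma}\label{lem:realize}
Every capture lamination is defined by some $P\in\LL$.
\end{lemma}

\begin{proof}
Let $Z$ be captured, and suppose that $K_{Z'}$ has been constructed. Collapse the hulls of $\sim_Z$ in $\wC$. The quotient is a sphere, in which $\ov\D$ becomes a tree of closed disks. By (3), the map $z\mapsto B_{Z'}(z^{\delta_Z})$ on $\wC\setminus\D$ descends to the quotient, and it sends the boundary of each of these disks onto the boundary of a disk of $K_{Z'}$ as an orientation preserving covering. Extend it over the disks by coning. We obtain a branched covering of degree $\delta_Z$, totally ramified at $\infty$, whose other critical values lie in $K_{Z'}$. Uniformizing gives $P_Z$.
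\end{proof}

Let $G$ be the graph of a capture lamination. It is bipartite, with \emph{Julia vertices} $x\in J$ and \emph{class vertices} $(Z,\Theta)$, where $\Theta$ is a class of $\sim_Z$, possibly a singleton. Two edges with the same endpoints count as a cycle. The map $\sigma$ acts on $G$. It is bijective on the edges at a Julia vertex and surjective on the edges at a class vertex, so it maps components onto components. A class is \emph{critical} if $\sigma$ is not injective on it, that is, if $b_Z(\Theta)$ is a critical point of $P_Z$. There are at most $2d-2$ critical classes, and the forward orbit of every nontrivial class contains one. Throughout the paper,
\[
N:=d^{2d-2}.
\]

\begin{lemma}\label{lem:graph}
Let $X$ be a component of $G$.
\begin{enumerate}
\item Any two Julia vertices of $X$ have the same image under some iterate of $f_0$. In particular, $v$ is constant on them.
\item If $X$ contains a nontrivial class, then $X$ is not periodic under $\sigma$.
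\item For all large $k$, the component $\sigma^kX$ is a tree with one Julia vertex.
\item If $\sigma^kX$ is a tree for all $k\ge0$, then $X$ has at most $N$ Julia vertices.
\end{enumerate}
\end{lemma}

\begin{proof}
Every class eventually maps to a singleton, which gives (1). Suppose $\sigma^sX=X$, and let $x$ be a Julia vertex of $X$. By (1), we have $f_0^k(x)=f_0^{k+s}(x)$ for some multiple $k$ of $s$. So $X$ contains a periodic point. All rays landing there belong to periodic components, and hence have trivial classes. This proves (2).

By (2), each critical class lies in at most one of $X,\sigma X,\sigma^2X,\dots$. After the last of these occurrences all classes are trivial, which gives (3). In the situation of (4), if $\sigma^kX$ has no critical class, then $\sigma:\sigma^kX\to\sigma^{k+1}X$ is a covering of a tree, and so an isomorphism. At each of the at most $2d-2$ other steps, $\sigma$ is at most $d$-to-one on Julia vertices.
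\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec:main}

In this section $P\in\LL$ is unobstructed and $P_n\in\inter\LL$ tends to $P$. Let $f_n$ realize $P_n$, with associated objects $h_n$, $K_{Z,n}$, $b_{Z,n}$ and $\psi_{Z,n}$. We build a topological model of the limit in Section \ref{sec:top} and compare $f_n$ with it in Section \ref{sec:proj}. Section \ref{sec:bound} contains the main estimate, Proposition \ref{prop:bound}. We finish the proof in Section \ref{sec:pf}.

\subsection{The topological model}\label{sec:top}

Let $X$ be a component of $G$ that contains a nontrivial class. Its \emph{web} is the union of the sets $\phi_Z(\text{hull of }\Theta)$ over the nontrivial classes $(Z,\Theta)$ in $X$. Since $G$ has no cycle, Lemma \ref{lem:graph} shows that a web consists of fewer than $N$ closed arcs or disks, attached in the pattern of a tree. So the webs are disjoint non-separating continua, and their diameters tend to $0$. By Moore's theorem \cite[Theorem 25.1]{Daverman}, collapsing each web to a point gives a sphere $S$. Let $q:\wC\to S$ be the quotient map, and put $\JJ:=q(J)$. The images of the webs are the \emph{pinched points}. They form a countable subset of $\JJ$. We fix a round metric on $S$, with balls $B(y,r)$.

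Choose continuous surjections $\kappa_Z:\ov\D\to K_Z$, depending only on $Q_Z$, with boundary values $b_Z$ and whose nontrivial fibers are exactly the hulls. Define $j_Z:K_Z\to S$ by $j_Z\circ\kappa_Z=q\circ\phi_Z$. Then $S\setminus\JJ$ is the disjoint union of the open sets $j_Z(\inter K_Z)$, and it is dense. Define $F:S\to S$ by
\[
F\circ q=q\circ f_0\ \text{ on }J,\qquad F\circ j_Z=j_{Z'}\circ P_Z\ \text{ on }K_Z.
\]
These formulas are compatible. The map $F$ is finite-to-one, and it is continuous because $\diam Z\to0$. We have $F^{-1}(\JJ)=\JJ$. On $S\setminus\JJ$, the iterates converge locally uniformly to the cycles formed by the points $j_U(0)$, where $U$ is periodic. Let
\[
C:=\{j_Z(z):z\in\C\text{ is a critical point of some }P_Z\}.
\]
This set has at most $2d-2$ points. Each point of $C\cap\JJ$ is pinched, and the forward orbit of each pinched point meets $C$.

\begin{lemma}\label{lem:nonrec}
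No point $c\in C\cap\JJ$ lies in the closure of $\{F^k(c):k\ge1\}$.
\end{lemma}

\begin{proof}
Otherwise $F^{k_i}(c)\to c$ for some $k_i\to\infty$. Take $x\in J\cap q^{-1}(c)$ and a limit point $y$ of $f_0^{k_i}(x)$. Then $y$ lies in the same web as $x$, so $v(y)=v(x)$. By Lemma \ref{lem:valence}, all rays landing at $y$ belong to periodic components. But $y$ lies in a web, so some ray of a captured component lands there.
\end{proof}

Since $f_0$ is expanding on $J$, there is $c_0>0$ such that every nondegenerate continuum in $J$ has a forward image of diameter at least $c_0$. The map $q|_J$ is finite-to-one. By compactness, we can fix $r_0>0$ such that $\diam q(A)>r_0$ for every continuum $A\subset J$ with $\diam A\ge c_0$. By Lemma \ref{lem:nonrec}, we may also assume that
\begin{equation}\label{eq:nonrec}
\operatorname{dist}(c,F^k(c))>r_0\qquad\text{for all }c\in C\cap\JJ\text{ and }k\ge1.
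\end{equation}

\begin{lemma}\label{lem:expansive}
If $E\subset\JJ$ is a continuum and $\diam F^k(E)\le r_0$ for all $k\ge0$, then $E$ is a point.
\end{lemma}

\begin{proof}
Suppose that $E$ is nondegenerate. Then so are its images. By \eqref{eq:nonrec}, each point of $C$ lies in $F^k(E)$ for at most one $k$. Replacing $E$ by an image, we may assume that no $F^k(E)$ meets $C$. Then $E$ contains no pinched point, so $A:=q^{-1}(E)$ is a nondegenerate continuum in $J$. Some $f_0^k(A)$ has diameter at least $c_0$, and then $\diam F^k(E)>r_0$.
\end{proof}

\begin{lemma}\label{lem:shrink}
Let $0<\rho\le r_0$. For all small $r>0$ there are numbers $\epsilon_k\le\rho$ tending to $0$ with the following property. If $E\subset S$ is a continuum, $y\in\JJ$ and $F^k(E)\subset\ov B(y,2r)$, then $\diam E\le\epsilon_k$.
\end{lemma}

\begin{proof}
Take $2r$ smaller than the distance from $\JJ$ to the attracting cycles. If $k_i\to\infty$ and $F^{k_i}(E_i)$ lies within $2r$ of $\JJ$, then every Hausdorff limit of the sets $E_i$ lies in $\JJ$.

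Suppose that the bound $\diam E\le\rho$ fails for some $E_i$ and $k_i$, with $r_i\to0$. Passing to a subcontinuum of $E_i$, we may assume that $\max_{j\le k_i}\diam F^j(E_i)=\rho$. Replacing $E_i$ by an image, we may assume that the maximum is attained at $j=0$. Let $E$ be a limit of the $E_i$, so that $\diam E=\rho$. If $k_i$ is bounded, an iterate of $F$ maps $E$ to a point, which is impossible. If $k_i\to\infty$, then $E$ contradicts Lemma \ref{lem:expansive}.

Now fix a small $r$. By what we have proved, all intermediate images $F^j(E)$, $j\le k$, have diameter at most $\rho$. If the diameters of the sets $E$ did not tend to $0$ uniformly as $k\to\infty$, a limit would again contradict Lemma \ref{lem:expansive}.
\end{proof}

We now fix $\rho\le r_0$ so small that every ball of radius $3\rho$, and its image under $F$, has diameter less than $\frac1{10}\diam S$. We then fix $r$ as in Lemma \ref{lem:shrink}, with $2r$ smaller than the distance from $\JJ$ to the forward orbit of $C\setminus\JJ$.

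\subsection{Projections to the model}\label{sec:proj}

There are homeomorphisms $\kappa_{Z,n}:\ov\D\to K_{Z,n}$, with boundary values $b_{Z,n}$, that converge uniformly to $\kappa_Z$. To see this, fix a small $\epsilon$. For each critical point $p\in\partial K_Z$ of $Q_Z$, let $\Delta_p\ni p$ be the component of the $Q_Z$-preimage of the $\epsilon$-disk about $Q_Z(p)$. Let $\Delta_{p,n}$ be the corresponding component for $Q_{Z,n}$. Away from these disks the parametrized boundaries converge smoothly. So there is a homeomorphism
\[
K_Z\setminus\textstyle\bigcup\Delta_p\to K_{Z,n}\setminus\bigcup\Delta_{p,n}
\]
that is close to the identity and respects the angles. Compose it with $\kappa_Z$. The remaining pieces of $\ov\D$ and of $K_{Z,n}$ are Jordan disks, cut out by crosscuts whose endpoints have the same angles, and we extend the homeomorphism over them. Finally, let $\epsilon\to0$ slowly as $n\to\infty$.

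We redefine $h_n$ on each $Z$ to be $\psi_{Z,n}\circ\kappa_{Z,n}\circ\phi_Z^{-1}$. It is still a homeomorphism of $\wC$. Put
\[
\pi_n:=q\circ h_n^{-1}:\wC\to S.
\]
The fibers of $\pi_n$ are connected. Hence preimages of connected sets are connected, and preimages of small balls are simply connected domains. Moreover,
\begin{equation}\label{eq:approx}
\pi_n\circ\psi_{Z,n}=j_Z\circ(\kappa_Z\circ\kappa_{Z,n}^{-1}),\qquad\sup_{u\in K_{Z,n}}|\kappa_Z\circ\kappa_{Z,n}^{-1}(u)-u|\to0.
\end{equation}
It follows that
\begin{equation}\label{eq:equiv}
\sup_{z\in\wC}\ \operatorname{dist}\big(\pi_n(f_n(z)),F(\pi_n(z))\big)\to0.
\end{equation}
Indeed, the two maps agree on $J(f_n)$. On each fixed $h_n(Z)$ we use \eqref{eq:approx}. For all but finitely many $Z$, it suffices to note that both maps send $h_n(Z)$ into the small set $q(\ov{Z'})$. By \eqref{eq:approx}, the projections of the critical points of $f_n$ tend to $C$.

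\begin{lemma}\label{lem:degree}
Let $y\in\JJ$ and $k\ge0$, and let $V$ be a component of $F^{-k}(B(y,r))$. Then $f_n^k$ is at most $N$-to-one on $\pi_n^{-1}(V)$ for all large $n$.
\end{lemma}

\begin{proof}
It suffices to prove the claim along a subsequence of any given subsequence. By \eqref{eq:equiv}, for large $n$ the map $f_n^k$ sends $\pi_n^{-1}(V)$ into $\Omega_k:=\pi_n^{-1}(B(y,2r))$. For $j<k$, let $\Omega_j$ be the component of $f_n^{-1}(\Omega_{j+1})$ that contains $f_n^j(\pi_n^{-1}(V))$. We may assume that the closure of $\pi_n(\Omega_j)$ converges to a continuum $E_j$. Then $F(E_j)=E_{j+1}$, and $\diam E_j\le\rho$ by Lemma \ref{lem:shrink}.

We show by downward induction that $\Omega_j$ is simply connected for large $n$. A Jordan curve in $\Omega_j$ projects into a closed ball of radius $2\rho$. The complement of this ball has connected preimage, so one side $D$ of the curve also projects into the ball. If $D\not\subset\Omega_j$, then $D$ contains a component of $f_n^{-1}(\wC\setminus\Omega_{j+1})$, and so $f_n(D)\supset\wC\setminus\Omega_{j+1}$. Then $S$ is covered by $\pi_n(f_n(D))$ and $\pi_n(\Omega_{j+1})$. This is impossible by \eqref{eq:equiv} and the choice of $\rho$.

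Thus $f_n:\Omega_j\to\Omega_{j+1}$ is injective for large $n$, unless $E_j$ meets $C$. By the choice of $r$, no $E_j$ meets $C\setminus\JJ$. By \eqref{eq:nonrec}, each point of $C\cap\JJ$ lies in at most one $E_j$. So at most $2d-2$ steps are not injective, and each has degree at most $d$.
\end{proof}

\subsection{A bound for moduli}\label{sec:bound}

The \emph{modulus} of a family of paths in $\wC$ is the infimum of the areas of the Borel conformal metrics that give every path length at least $1$. It is monotone and subadditive. For a set $\OO$ of continua in $S$, let $m_n(\OO)$ be the modulus of the family of paths $\gamma$ with $\pi_n(\gamma)\in\OO$. Let $\KK(\eta)$ be the set of continua in $S$ of diameter at least $\eta>0$. It is compact in the Hausdorff topology. Since $\pi_n$ is uniformly continuous, $m_n(\KK(\eta))$ is finite. Put
\[
M_n:=1+m_n(\KK(r/4)).
\]

A \emph{pair of level $k$} consists of a component $V$ of $F^{-k}(B(y,r))$ and a component $V'\subset V$ of $F^{-k}(B(y,r/2))$, for some $y\in\JJ$. Note that $\diam V\le\epsilon_k$.

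\begin{lemma}\label{lem:pair}
Let $(V,V')$ be a pair of level $k$. For all large $n$, there is a metric of area at most $NM_n$, supported on $\pi_n^{-1}(V\setminus\ov{V'})$, that gives length at least $1$ to every path whose projection meets both $V'$ and $S\setminus V$.
\end{lemma}

\begin{proof}
Take a metric of area at most $M_n$ that is admissible for the paths projecting to elements of $\KK(r/4)$. Pull it back by $f_n^k$ and restrict it to $\pi_n^{-1}(V\setminus\ov{V'})$. The area bound follows from Lemma \ref{lem:degree}. Each path in question has a subpath in this region whose projection joins $\partial V'$ to $\partial V$. The $F^k$-image of this projection has diameter at least $r/2$. By \eqref{eq:equiv}, for large $n$ the $f_n^k$-image of the subpath projects to an element of $\KK(r/4)$.
\end{proof}

For an open set $O\subset S$, let $\KK(\eta,O)$ be the set of continua in $\KK(\eta)$ that meet $O$. It is open in $\KK(\eta)$.

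\begin{lemma}\label{lem:point}
Let $\eta,\epsilon>0$. Every $y\in S$ has a neighborhood $O$ such that $m_n(\KK(\eta,O))\le\epsilon M_n$ for all large $n$. If $y\notin\JJ$, we can achieve $m_n(\KK(\eta,O))\le\epsilon$.
\end{lemma}

\begin{proof}
Suppose first that $y=j_Z(u)$ with $u\in\inter K_Z$. Take a small round annulus centered at $u$, so thick that the paths crossing it have modulus less than $\epsilon$. By \eqref{eq:approx}, if $O$ is small and $n$ is large, every path in question crosses the image of this annulus under the conformal map $\psi_{Z,n}$.

Now let $y\in\JJ$, and take an integer $\ell>N/\epsilon$. Pulling back the balls centered at the points $F^k(y)$, we find pairs $(V_i,V_i')$, $1\le i\le\ell$, with
\[
y\in V_i',\qquad\diam V_1<\eta,\qquad V_{i+1}\subset V_i'.
\]
Put $O:=V'_\ell$. The $\ell$ metrics of Lemma \ref{lem:pair} have disjoint supports. Their average is admissible, and has area at most $NM_n/\ell$.
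\end{proof}

The next lemma is the place where the conformal geometry of $f_0$ enters.

\begin{lemma}\label{lem:tiles}
Let $\eta,\epsilon>0$. There is an open set $\OO\subset\KK(\eta)$ with $m_n(\OO)\le\epsilon M_n$ for all large $n$, which contains every $E\in\KK(\eta)$ that lies in $\JJ$ and has no pinched point.
\end{lemma}

\begin{proof}
Cover $J$ by small continua $A_1,\dots,A_s\subset J$. We require that $q(A_i)\subset B(y_i,r/2)$ for some $y_i\in\JJ$, and that $A_i$ lies in a round disk $\Delta_i$ whose double avoids the postcritical set of $f_0$. A \emph{tile} of level $k$ and type $i$ is the image of $A_i$ under an inverse branch of $f_0^k$ on $\Delta_i$. By the Koebe distortion theorem,
\[
a_k:=\sum_{T\text{ of level }k}(\diam T)^2\le\mathrm{const}\cdot\sum_{i=1}^s\operatorname{area}\big(f_0^{-k}(\Delta_i)\big).
\]
The sets $f_0^{-k}(\Delta_i)$ eventually lie in any neighborhood of $J$, and $J$ has zero area. Hence $a_k\to0$.

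Choose $c>0$ such that $q$ maps sets of diameter less than $c$ to sets of diameter less than $\eta$. Fix $k$ with $\epsilon_k<\eta$ and $sN^2a_k\le\epsilon c^2$. From now on all tiles have level $k$. Since a tile $T$ of type $i$ is connected, there is a pair $(V_T,V_T')$ over $y_i$ with $q(T)\subset V_T'$. Let
\[
\OO:=\Big\{E\in\KK(\eta):\sum_{T:\ V_T'\cap E\neq\emptyset}\diam T\ge c\Big\}.
\]
This set is open, because the sets $V'_T$ are open. If $E\in\KK(\eta)$ lies in $\JJ$ and has no pinched point, then $q^{-1}(E)$ is a continuum in $J$ of diameter at least $c$. The diameters of the tiles that meet it add up to at least $c$. So $E\in\OO$.

Let $\varrho_T$ be the metric of Lemma \ref{lem:pair} for $(V_T,V_T')$. Since $\diam V_T<\eta$, the metric
\[
\varrho:=\frac1c\sum_T(\diam T)\,\varrho_T
\]
is admissible for the paths projecting to elements of $\OO$. For the tiles $T$ of type $i$, the sets $h_n(T)$ are disjoint, and $f_n^k$ maps each of them onto $h_n(A_i)$. By Lemma \ref{lem:degree}, at most $N$ of these tiles share the same $V_T$. So at most $sN$ terms of the sum are nonzero at any point. The Cauchy--Schwarz inequality gives
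\[
\operatorname{area}(\varrho)\le c^{-2}\,sN\sum_T(\diam T)^2\,NM_n\le\epsilon M_n.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:bound}
For each $\eta>0$, the sequence $m_n(\KK(\eta))$ is bounded.
\end{proposition}

\begin{proof}
Enumerate the pinched points as $p_1,p_2,\dots$. By Lemmas \ref{lem:point} and \ref{lem:tiles}, the compact space $\KK(\eta)$ is covered by the following open sets, where each bound holds for large $n$:
\begin{itemize}
\item for each $y\notin\JJ$, a set $\KK(\eta,O)$ with $y\in O$ and $m_n\le1$;
\item for each $i\ge1$, a set $\KK(\eta,O)$ with $p_i\in O$ and $m_n\le2^{-i-2}M_n$;
\item the set $\OO$ of Lemma \ref{lem:tiles}, with $m_n\le M_n/4$.
\end{itemize}
A finite subcover gives a constant $L(\eta)$ such that
\[
m_n(\KK(\eta))\le L(\eta)+M_n/2\qquad\text{for all large }n.
\]
Taking $\eta=r/4$ shows that $M_n$ is bounded. The claim for every $\eta$ follows.
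\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{sec:pf}

\begin{proof}[Proof of Theorem \ref{main}]
Conjugating $f_n$, we may assume that $\pi_n$ sends $0,1,\infty$ to three fixed distinct points of $S$.

We first show that the maps $\pi_n$ are equicontinuous. Let $\eta$ be small. Fix $s_0$ such that a closed spherical disk of radius $s_0$ contains at most one of $0,1,\infty$. The circles about a point $z$ with radii in $[s,s_0]$ form a family whose modulus tends to $\infty$ as $s\to0$. By Proposition \ref{prop:bound}, there is $s>0$, independent of $z$ and $n$, such that one of these circles projects into a ball of radius $\eta$. Then one side of the circle projects into the closed ball. It is the inner side, because the outer side contains two of $0,1,\infty$.

So along a subsequence, $\pi_n$ converges uniformly to a surjection $\pi:\wC\to S$. Suppose that $\pi(z)=\pi(z')=y$ with $z\ne z'$. Take a round disk $\Delta$ and $\eta>0$ such that $\pi(\Delta)$ avoids $B(y,3\eta)$. For any small ball $O$ about $y$ and all large $n$, the domain $\pi_n^{-1}(O)$ contains a continuum joining $z$ to $z'$. The modulus of the paths from such a continuum to $\Delta$ has a positive lower bound that depends only on $z,z'$ and $\Delta$. These paths project to elements of $\KK(\eta,O)$. Since $M_n$ is bounded, this contradicts Lemma \ref{lem:point}. Hence $\pi$ is a homeomorphism.

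By \eqref{eq:equiv}, the maps $f_n$ converge uniformly on $\wC$ to $g:=\pi^{-1}\circ F\circ\pi$. So $g$ is a rational map of degree $d$. Its Julia set is $\pi^{-1}(\JJ)$, its Fatou set is a union of superattracting basins, and its critical set is $\pi^{-1}(C)$. By Lemma \ref{lem:nonrec}, it is semi-hyperbolic. By \eqref{eq:approx}, the map $\pi^{-1}\circ j_Z=\lim\psi_{Z,n}$ is conformal on $\inter K_Z$.

The objects $S$, $F$ and $j_Z$ depend only on $P$. Thus any two limits obtained in this way, from any sequences tending to $P$, are conjugate by a homeomorphism that is conformal on the Fatou set. By Theorem \ref{thm:rigid}, they define the same point of $\mathrm{rat}_d$.
\end{proof}

\section{The boundedness of capture components}\label{sec:bdd}

We now turn to obstructed parameters. In Section \ref{sec:draw} we draw the graph $G$ in the dynamical plane. Section \ref{sec:key} contains two lemmas: the first reduces to rational parameters, and the second excludes parabolic limits. We prove Theorem \ref{thm:bdd} in Section \ref{sec:pf-bdd} and give applications in Section \ref{sec:app}.

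\subsection{Cycles in the dynamical plane}\label{sec:draw}

Let $P\in\LL$ and $0<t<1$. Let $f_t$ realize the parameter $P^t$ of \eqref{eq:stretch}, with associated maps $h_t$ and $\psi_{Z,t}$. We choose $h_t$ on the Fatou components as in Section \ref{sec:proj}. To a ray $R=(Z,\theta)$ we assign the arc
\[
e_t(R):=\psi_{Z,t}\big(\{t^{1/D_Z}B_Z(se^{2\pi i\theta}):1\le s\le t^{-1/D_Z}\}\big),
\]
where $B_Z$ belongs to $P$. It joins a point that depends only on the class of $\theta$ to the point $h_t(x_Z(\theta))$. These arcs embed every finite subgraph of $G$ in $\wC$. If $Z$ is captured, then $f_t(e_t(R))=e_t(\sigma R)$. If $Z$ is periodic, then $e_t(R)=\psi_{Z,t}([t,1]e^{2\pi i\theta})$.

All edges of a cycle belong to captured components. So a cycle gives a Jordan curve $\gamma_t$ that avoids the periodic Fatou components and the periodic points of $f_t$. We will use the following observation.
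\begin{equation}\label{eq:tree}
\begin{minipage}{0.82\textwidth}
If a nonconstant rational map $f$ sends a Jordan curve into a finite tree $T$, then each side $D$ of the curve satisfies $f(D)\supset\wC\setminus T$.
\end{minipage}
\end{equation}
Indeed, $f(D)$ is open, its boundary lies in $T$, and $\wC\setminus T$ is connected and dense.

A cycle is \emph{final} if it lies in a component $X$ such that $\sigma^kX$ is a tree for all $k\ge1$. By Lemma \ref{lem:graph}, every obstructed parameter has a final cycle. The tree $\sigma X$ is then finite, has at most $N$ Julia vertices, and is disjoint from $X$.

\subsection{Key lemmas}\label{sec:key}

Note that $P$ is rational if and only if all critical values of the $Q_Z$ on the unit circle are roots of unity.

\begin{lemma}\label{lem:closing}
Every obstructed parameter is a limit of rational obstructed parameters.
\end{lemma}

\begin{proof}
Let $P$ have a cycle. Choose $k$ such that $f_0^k$ maps all its Julia vertices to one point $w$, and the rays $R_1,\dots,R_m$ landing at $w$ belong to periodic components. Let $\mathcal R$ be the finite set of rays $R$ such that $\sigma^jR$ lands at $w$ for some $j\le k$. We first find rational rays $R^*$, arbitrarily close to the rays $R\in\mathcal R$, such that $R\mapsto R^*$ commutes with $\sigma$ within $\mathcal R$ and preserves the property of landing together. If $w$ is (pre)periodic, take $R^*=R$.

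Otherwise, choose $a<b$, with $a$ and $b-a$ large, such that $\sigma^aR_i$ is very close to $\sigma^bR_i$ for each $i$. The inverse branch of $f_0^{b-a}$ that takes $f_0^b(w)$ to $f_0^a(w)$ contracts a small disk into itself. The corresponding inverse branches of $\sigma^{b-a}$ contract small intervals of rays about $\sigma^aR_i$ into themselves. By continuity, the branches are compatible with the landing map. Iterating them on the tuple $(\sigma^aR_i)_i$, we obtain in the limit periodic rays that land together. Pull these back along the orbit of $w$. Since $a$ is large, we get rational rays $R_i^*$, close to $R_i$, that land together. For $R\in\mathcal R$ the integer $j$ is unique, since $w$ is not periodic. We define $R^*$ by pulling back with the local inverse of $\sigma^j$.

For each periodic $U$, consider the components $Z$ whose first periodic image is $U$. Let $\Sigma_U\subset\RZ$ be the finite set of angles of the critical values of their polynomials $Q_Z$ on the unit circle. Choose a diffeomorphism $\chi_U$ of $\C$ that preserves $\D$, is $C^1$-close to the identity, and is the identity near $\infty$. We require that it move $\Sigma_U$ to rational angles, and that it do so according to $R\mapsto R^*$ wherever this is defined. Lift successively to the captured components and straighten. This gives a parameter $P^*\in\LL$ close to $P$, and quasiconformal maps $\chi_Z$ close to the identity, with
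\[
P_Z^*\circ\chi_Z=\chi_{Z'}\circ P_Z\qquad\text{for captured }Z.
\]
The parameter $P^*$ is rational. The maps $\chi_Z$ carry the lamination of $P$ to that of $P^*$, and they send each edge $R$ of the cycle to $R^*$. So $P^*$ is obstructed.
\end{proof}

The rescaling in the next proof is similar to the one used for limits of external rays in \cite{PZ}.

\begin{lemma}\label{lem:tails}
Let $P$ be rational and let $t_n\nearrow1$. Suppose that maps $f_n$ realizing $P^{t_n}$ converge to a rational map $g$ of degree $d$. Then $g$ has no parabolic cycle. Moreover, for every $\sigma$-periodic ray $(U,\theta)$ and every sequence $s_n\nearrow1$,
\[
\diam\psi_{U,n}([s_n,1]e^{2\pi i\theta})\to0.
\]
\end{lemma}

\begin{proof}
We pass to subsequences freely. The superattracting cycles of $f_n$ converge to superattracting cycles of $g$. So each periodic component $h_n(U)$ contains a disk of fixed radius about its periodic point. It omits the continuum $J(f_n)$, whose diameter is bounded below. Hence $\psi_{U,n}$ converges on $\D$ to a univalent map $\psi_U$.

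Suppose that $g$ has an immediate parabolic basin $\mathcal B$. Let $\mathcal R$ be the finite set of periodic rays in the forward orbits of the critical classes. Choose $p$ such that $g^p(\mathcal B)=\mathcal B$ and $\sigma^p$ fixes each element of $\mathcal R$. For $R=(U,\theta)\in\mathcal R$, the maps
\[
\Psi_{R,n}(\zeta):=\psi_{U,n}\big(t_n^{\,\zeta}e^{2\pi i\theta}\big),\qquad\operatorname{Re}\zeta>0,
\]
form a normal family. A limit $\Psi_R$ satisfies $g^p(\Psi_R(\zeta))=\Psi_R(\lambda_R\zeta)$, where $\lambda_R=\deg(f_0^p|_U)>1$. By Hurwitz's theorem, $\Psi_R$ is either univalent or a constant fixed by $g^p$, and the univalent ones have pairwise disjoint images. Such an image is invariant under $g^p$ and omits a neighborhood of $\psi_U(0)$, so it lies in the Fatou set. Let $\mathcal R_0$ be the set of $R$ for which $\Psi_R$ is univalent with image in $\mathcal B$.

Let $c\in\mathcal B$ be a critical point of $g^p$. It is a limit of critical points $c_n$ of $f_n^p$. A fixed iterate of $f_n$ sends $c_n$ to $\psi_{U,n}(t_nu)$, where $u$ is $0$ or a critical value of some $Q_Z$. We have $|u|=1$, since $c$ is not in an attracting basin. As $P$ is rational, some $g^{pj}(c)$ lies on $\Psi_R(\mathbb R_+)$ with $R\in\mathcal R$. This point is in $\mathcal B$ and is not fixed, so $R\in\mathcal R_0$.

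Let $\varphi:\mathcal B\to\C$ be the Fatou coordinate, with $\varphi\circ g^p=\varphi+1$. Let $\chi_0$ be its inverse from a right half-plane onto a petal. Since $g^p$ is an automorphism of the image of $\Psi_R$, the maps $\varphi\circ\Psi_R$, $R\in\mathcal R_0$, are univalent and have disjoint images $\Omega_R$. The curves $\ell_R:=\varphi(\Psi_R(\mathbb R_+))$ are properly embedded and invariant under $\zeta\mapsto\zeta\pm1$. By the previous paragraph, they contain all critical values of $\varphi$. So $\varphi$ is a covering over each component of $\C\setminus\bigcup\ell_R$. We call these components \emph{strips}. They are simply connected and translation invariant.

On each $\Omega_R$ and on each strip, there is a branch $\chi$ of $\varphi^{-1}$ with $\chi(\zeta+1)=g^p(\chi(\zeta))$. On $\Omega_R$, take $\Psi_R\circ(\varphi\circ\Psi_R)^{-1}$. On a strip, take the branch that agrees with $\chi_0$ along a path from $\zeta_0$ to $\zeta_0+1$ lying far to the right. Every such branch satisfies $\chi(\zeta+j)=\chi_0(\zeta+j)$ for large $j$. The overlaps of the domains are the components of the sets $\Omega_R\setminus\ell_R$, which are translation invariant. So the branches agree on the overlaps, and define a nonconstant holomorphic map $\C\to\mathcal B$. This is impossible. Thus $g$ has no parabolic cycle.

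Now let $(U,\theta)$ be a ray of period $p$. The curve $\psi_U((0,1)e^{2\pi i\theta})$ is invariant under $g^p$ and lies in an attracting basin. By the usual Snail Lemma argument \cite[Section 18]{Milnor06}, it lands at a repelling or parabolic fixed point $z_0$ of $g^p$. So $z_0$ is repelling. On any sufficiently small disk about $z_0$, the local inverse of $f_n^p$ is a contraction for large $n$. This disk contains a fundamental segment of $\psi_{U,n}((0,1)e^{2\pi i\theta})$ with fixed parameters, and hence the whole tail beyond it. The second claim follows.
\end{proof}

\begin{proposition}\label{prop:diverge}
If $P$ is rational and obstructed, then $\Phi(P^t)$ leaves every compact subset of $\mathrm{rat}_d$ as $t\nearrow1$. Consequently, $\Phi$ is unbounded in every neighborhood of an obstructed parameter.
\end{proposition}

\begin{proof}
Otherwise, we are in the situation of Lemma \ref{lem:tails}. Let $\gamma_n$ be the Jordan curve given by a cycle. Some $f_0^k$ maps all Julia vertices of the cycle to a periodic point $w$. Then $f_n^k(\gamma_n)$ lies in the tree
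\[
T_n:=\bigcup_{(U,\theta)\text{ landing at }w}\psi_{U,n}\big([t_n^{d^k},1]e^{2\pi i\theta}\big).
\]
By Lemma \ref{lem:tails}, $\diam T_n\to0$. Since $f_n^k\to g^k$ uniformly and $g^k$ is finite-to-one, $\diam\gamma_n\to0$. So one side of $\gamma_n$ shrinks to a point, and so does its image under $f_n^k$. This contradicts \eqref{eq:tree}. The last claim follows from Lemma \ref{lem:closing}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:bdd}}\label{sec:pf-bdd}

\begin{proof}[Proof of Theorem \ref{thm:bdd}]
Lemmas \ref{lem:realize} and \ref{lem:closing} show that (2) implies (3). Lemma \ref{lem:realize} and Proposition \ref{prop:diverge} show that (3) implies (1). Suppose that (2) fails. By Theorem \ref{main}, the map $\Phi$ has a limit at every point of $\LL$, so it extends continuously to $\LL$. Hence (1) fails, and $\ov{\CC(f_0)}=\Phi(\LL)$. For $P\in\partial\LL$, the limit map has a critical point in its Julia set. So the boundary is $\Phi(\partial\LL)$. It is a continuous image of a sphere, and is therefore locally connected.

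It remains to give the algorithm. Since $f_0$ is hyperbolic and postcritically finite, the maps $\phi_Z$ can be computed on $\ov\D$ to any accuracy. For each $k$, one can also compute a finite list of Fatou components that includes all those of diameter at least $1/k$. We run two searches in parallel.

\smallskip
\noindent{\bf First search.} A rational capture lamination is given by finite data, since it is determined by its restriction to the components that meet the critical orbits. Landing points of rational rays are (pre)periodic, and so algebraic, and we can decide whether two of them coincide. We enumerate the rational capture laminations and the finite subgraphs formed by their nontrivial classes, and stop on finding a cycle. This search stops if and only if (3) holds.

\smallskip
\noindent{\bf Second search.} Fix a set $A\subset J$ of $N+1$ periodic points, at mutual distances greater than $2c'$. Choose $c>0$ such that $f_0$ maps every disk of radius $c$ into the disk of radius $c'$ about the image of its center. For $k>2dN/c$, a \emph{$k$-loop} consists of a parameter $P\in\LL$, two points $a_1,a_2\in f_0^{-1}(A)$, and a cyclic sequence of at most $dN$ triples $(Z_i,\theta_i,\theta_i')$, with $Z_i$ in the $k$-th list, such that:
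\begin{itemize}
\item $b_{Z_i}(\theta_i)=b_{Z_i}(\theta_i')$;
\item the points $x_{Z_i}(\theta_i)$ and $x_{Z_i}(\theta'_i)$ are at distance at least $c$ from $a_1$ and $a_2$;
\item the distance from $x_{Z_i}(\theta_i')$ to $x_{Z_{i+1}}(\theta_{i+1})$ is at most $dN/k$;
\item the closed curve formed by the rays $(Z_i,\theta_i)$, $(Z_i,\theta_i')$ and by geodesic segments across the gaps is not null-homotopic in $\wC\setminus\{a_1,a_2\}$.
\end{itemize}
The first three conditions are closed conditions on computable continuous functions on a compact space. Near the set that they define, the last one is given by a computable, locally constant winding number. So if there is no $k$-loop, a finite computation certifies this. The second search dovetails these computations over all $k$, and stops when one succeeds. We claim that $k$-loops exist for all $k$ if and only if (2) holds.

Suppose that $P$ has a final cycle, in a component $X$. The cycle has at most $dN$ Julia vertices. Some $a\in A$ is at distance greater than $c'$ from the Julia vertices of $\sigma X$. By \eqref{eq:tree}, the curve $h_t^{-1}(\gamma_t)$ separates two points $a_1,a_2\in f_0^{-1}(a)$. They are at distance at least $c$ from the Julia vertices of the cycle. Replace each crosscut of this curve by the corresponding two rays, and drop the components that are not in the $k$-th list. This does not change the homotopy class in $\wC\setminus\{a_1,a_2\}$, so we obtain a $k$-loop.

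Conversely, take a $k$-loop for every $k$. Along a subsequence, the points $a_1,a_2$ and the number of triples are constant, the parameters tend to some $P$, the angles converge, and each $Z_i$ is either constant or shrinks to a point. The curves converge to a closed curve in $\wC\setminus\{a_1,a_2\}$ that is not null-homotopic. This curve is the image of a closed walk in the graph of $P$, where edges are drawn as internal rays. A closed walk in a forest is contractible within its own edges. So $P$ is obstructed.

Thus exactly one of the two searches stops.
\end{proof}

\subsection{Applications}\label{sec:app}

We begin with a condition that excludes cycles.

\begin{proposition}\label{prop:fixed}
Suppose that all fixed points of $f_0$ lie in a connected set $Y$ which is a union of periodic Fatou components and periodic points. Then $\CC(f_0)$ is bounded.
\end{proposition}

\begin{proof}
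Otherwise some $P$ has a final cycle. The map $f_t$ sends the corresponding curve $\gamma_t$ into a finite tree $T$ disjoint from $\gamma_t$. Let $D$ be a side of $\gamma_t$, and choose a coordinate with $\infty\notin\ov D\cup T$. Since $T$ is contractible, the winding number of $f_t(z)-z$ along $\partial D$ equals that of $a-z$ for a point $a\in T$. So it is $0$ or $1$. By \eqref{eq:tree}, the map $f_t$ has a pole in $D$. By the argument principle, it has a fixed point in $D$.

Hence $\gamma_t$ separates two fixed points. But $h_t(Y)$ is connected, avoids $\gamma_t$, and contains all fixed points of $f_t$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:newton}]
The fixed points of a Newton map are the roots and $\infty$, and $\infty$ lies on the boundary of the immediate basin of each root. So Proposition \ref{prop:fixed} applies. Every map in $\ov{\CC(f_0)}$ has $d$ distinct superattracting fixed points, and is therefore conjugate to a Newton map \cite{Head}. The rest follows from Theorem \ref{thm:bdd}.
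\end{proof}

\begin{example}\label{ex}
Let $a=\frac45-\frac1{\sqrt{10}}$ and $a'=\frac45+\frac1{\sqrt{10}}$, and put
\[
f_0(z):=\frac{500a}{27}\cdot\frac{z^2(z-1)^3}{z-27/25}=a+\frac{500a}{27}\cdot\frac{(z-a)^2(z-a')^2(z+1/5)}{z-27/25}.
\]
The critical points $0,a,\infty$ are fixed, while $1\mapsto0$ and $a'\mapsto a$. The map $f_0$ is an increasing homeomorphism of $[0,a]$. Its fixed points in $(0,a)$ are repelling, so there is exactly one, say $w$. By real symmetry, $[0,w]$ and $[w,a]$ are internal rays. The graph $f_0^{-1}([0,a])$ has five edges. The edges $[-1/5,0]$, $[0,a]$ and $[a,1]$ exhaust those at $-1/5$, $0$ and $a$. So the other two join $1$ to $a'$.

These two edges consist of two rays in the component of $1$ and two rays in the component of $a'$. Identify the rays in each pair, and pull the identifications back. This gives a capture lamination with a cycle. So $\CC(f_0)\subset\mathrm{rat}_5$ is unbounded.
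\end{example}

Finally, let $\HH$ be any hyperbolic component with connected Julia sets. It contains a postcritically finite map $f_0$ \cite{McMullen,Milnor12}. For $[f]\in\HH$, uniformize the periodic Fatou components by $\D$, with the periodic points at $0$. Then $f$ acts between them by Blaschke products. For $0\le s<1$, let $\HH_s$ be the set of classes for which all zeros of these products have modulus at most $s$. The sets $\HH_s$ exhaust $\HH$, and $\HH_0=\CC(f_0)$.

\begin{corollary}\label{cor:fiber}
For each $s<1$, the set $\HH_s$ is bounded if and only if no capture lamination of $f_0$ is obstructed.
\end{corollary}

\begin{proof}
By Theorem \ref{thm:bdd}, it suffices to show that $\HH_s$ is bounded if $\HH_0$ is. The Blaschke products in question form a compact family, and are uniformly quasiconformally conjugate to monomials near the unit circle. So surgery in the periodic components conjugates each map in $\HH_s$, near its Julia set and with uniformly bounded dilatation, to a map whose periodic components carry monomials. By the proof of Proposition \ref{prop:param}, this map lies in $\HH_0$.

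Hence the classes in $\HH_s$ have representatives that are equicontinuous on their Julia sets, and these Julia sets are continua with diameters bounded below. If a sequence of such representatives degenerated, it would map arbitrarily small disks about a hole over the complements of arbitrarily small disks \cite[Section 4]{DeMarco}. Since Julia sets are completely invariant, this contradicts equicontinuity.
\end{proof}

\end{document}
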